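\documentclass[10pt,journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\jj}{{\rm j}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mb}[1]{\mathbf{#1}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\cc}{\mathsf{c}}

\begin{document}
\title{On the Uncomputability of the Capacity of Gaussian Relay Networks and Interference Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper asks whether the capacity of Gaussian networks with interference and cooperation, which in many cases is known to within a gap, can be determined exactly.
Two models are considered: (i) the single-antenna $K$-user interference channel with half-duplex or full-duplex {\em causal cognition}, which includes acyclic Gaussian relay networks, and (ii) the five-user multi-antenna interference channel without cooperation.
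For both, capacity is shown to be {\em uncomputable}: no algorithm, given rational channel gains, approximates it to within any fixed number of bits.
More precisely, every upper bound that an algorithm can evaluate is loose by $\Omega(K)$ bits on some relay networks with $K$ transmitting nodes, and by $\Omega(N)$ bits on some five-user channels with $N$ antennas.
Since the capacity of relay networks is known to within $O(K)$ bits, no converse technique can improve the order of that gap.
The key step shows that a multicast code which achieves capacity while causing the least possible interference yields, through its posterior covariance, a space-time design made of orthogonal matrices. The existence of such designs is then shown to encode the halting problem, by means of the theorem ${\rm MIP}^*={\rm RE}$.
\end{abstract}

\section{Introduction}
In a heterogeneous wireless network many radios share one band, and some of them can overhear and assist the others. To judge a cooperation protocol one needs to know how far it operates from capacity. The basic model of this situation is the Gaussian Causal Cognitive Interference Channel (G-CCIC), where a cognitive source listens to a primary source, PTx, and helps it reach its destination, PRx. For two users and Half-Duplex (HD) operation, Cardone, Tuninetti, Knopp and Salim \cite{source} found the sum-capacity of the symmetric, $Z$- and $S$-channels to within a constant gap. Their work is part of a broad program \cite{etw,adt} that replaces exact capacity by approximations valid at every SNR.

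The gaps obtained in this program grow with the number of nodes or antennas. It is natural to regard them as provisional, and to expect that better codes and better upper bounds will remove them. In this paper we show that, for general networks, this cannot happen. The channels we use are memoryless, have fixed gains known to all nodes, and have independent Gaussian noises.

\subsection{Related Work}
{\bf Interference channels:}
The two-user Gaussian Interference Channel (IC) is solved to within one bit \cite{etw}, and its Multiple-Input-Multiple-Output (MIMO) version to within a gap that depends only on the numbers of antennas \cite{kv}. Constant gap results with source cooperation appear in \cite{pv,ctk} for Full-Duplex (FD) links, in \cite{wt} for conferencing links, and in \cite{source,wpvw} for HD links.

{\bf Relay networks:}
The cut-set bound is within $O(K)$ bits of the capacity of a Gaussian relay network with $K$ nodes, in FD \cite{adt,nnc} and in HD \cite{hdrelay}. Courtade and \"Ozg\"ur \cite{co} asked whether a sublinear gap is possible. Wu and \"Ozg\"ur \cite{wo} showed that it is not, {\em for the cut-set bound}. Stronger converses have since been found for one relay \cite{lo,egn}. These works leave open whether some other bound is tight, or has a sublinear gap.

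{\bf Computability:}
K\"orner \cite{korner} proposed computability as a test of whether a capacity problem has been solved. Exact solvability of network coding is undecidable \cite{li}, as are exact membership problems for entropy vectors \cite{ky,yashfe}. Such results do not exclude numerical approximation to any desired accuracy. Uncomputability of capacity is known for channels with memory \cite{ep}, and nonlocal games were used in \cite{lals} to build multiple access channels on which entangled senders have an advantage. We are not aware of an earlier uncomputability result for Gaussian networks.

{\bf Tools:}
Our source of undecidability is the theorem ${\rm MIP}^*={\rm RE}$ of Ji, Natarajan, Vidick, Wright and Yuen \cite{mip}, used only as a statement about matrices. That second moments of unitary matrices capture the related Connes embedding problem goes back to Kirchberg; see \cite{dj}. Our designs generalize the space-time codes of \cite{alamouti,tjc}. We measure interference by mutual information, as in \cite{be}, and use the derivative formulas of \cite{gsv,pp} and the corner-point argument of \cite{pw}. The tension between beamforming and independent information is familiar from diamond networks \cite{sk}. Reductions from several flows to one flow appear, for other models, in \cite{hhlk}.

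\subsection{Contributions}
Our results are as follows.

$\bullet$ Every computable upper bound on the capacity of single-antenna Gaussian relay networks is loose by $\Omega(K)$ bits on some networks (Theorem~\ref{thm:relay}). This extends the conclusion of \cite{wo} from the cut-set bound to all computable bounds. In particular, the sum-capacity of the $K$-user G-CCIC is uncomputable, in HD and in FD.

$\bullet$ The capacity region of the five-user Gaussian MIMO IC is uncomputable, even to within any constant gap (Theorem~\ref{thm:ic}).

$\bullet$ Both results rest on a converse that extracts orthogonal matrices from an arbitrary, possibly nonlinear, code (Theorem~\ref{thm:rigid}).

The theorems concern classes of channels with an unbounded number of nodes or antennas. They do not settle the exact capacity of the two-user single-antenna channel of \cite{source}.

\subsection{Paper Organization}
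Section~\ref{sec:model} defines the channels and the notion of an effective upper bound. Section~\ref{sec:design} relates minimum interference to space-time designs. Sections~\ref{sec:relay} and~\ref{sec:ic} treat the G-CCIC and the MIMO IC. Section~\ref{sec:concl} lists open questions. Proofs are in the Appendices.

\section{Channel Model}
\label{sec:model}
Logarithms are natural, $[a:b]=\{a,\ldots,b\}$, and $|\cdot|$ is the Euclidean norm. A complex number is called rational if its real and imaginary parts are. All channel gains are rational, all noises $Z$ have independent $\mathcal{CN}(0,1)$ entries, and each transmit antenna has average power at most one. Achievability means vanishing average error probability \cite{egk}. Encoders may use private randomness.

The single-antenna $K$-user G-CCIC has outputs
\begin{align}
Y_{\mathsf{f},i}=(1-M_i)\sum_{l<i}c_{il}M_lX_l+Z_{\mathsf{f},i},
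\qquad
Y_i=\sum_{l=1}^{K}h_{il}M_lX_l+Z_i,
\qquad i\in[1:K],
\label{eq:model}
\end{align}
at source $i$ and destination $i$, respectively. Pair~1 is PTx--PRx. The state $M_i\in\{0,1\}$ says whether source $i$ listens or transmits. The pair $(X_i,M_i)$ may depend on the message of source $i$ and on its past observations. This is HD with {\em random switch}, and $K=2$ is the model of \cite{source}. With {\em deterministic switch} the states are fixed in advance. In FD all factors $M_l$ and $1-M_i$ are replaced by one. The three sum-capacities satisfy
$\mathsf{C}^{\rm(det)}\le\mathsf{C}^{\rm(rand)}\le\mathsf{C}^{\rm(FD)}$.
If $h_{il}=0$ for all $i\ge2$, only the primary message can be delivered, and we call the channel a {\em relay network}.

The five-user MIMO IC has outputs $Y_i=\sum_{l}\mb{H}_{il}X_l+Z_i$, five independent messages, and no cooperation. Its total number of antennas is $N$. Its capacity region is described by the weighted sum-capacities $\mathsf{C}_\mu=\max\sum_i\mu_iR_i$, where $\mu$ is a rational probability vector.

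An {\em effective upper bound} is an algorithm that, given a channel (and $\mu$, for the MIMO IC), prints a finite or infinite list of rational numbers, none smaller than the capacity in question. Its value $\mathsf{U}$ is the infimum of the list. Running time is unrestricted. Any bound that can be evaluated numerically with guaranteed accuracy is of this type, and so is the limit of any algorithmically generated hierarchy of such bounds.

For a random vector $A\in\mathbb{C}^m$ with finite second moment let
$\Phi(A):=I(A;A+Z)=h(A+Z)-h(Z)$, with $Z$ independent of everything else. For arbitrarily dependent $A,A',T$ and any function $g$,
\begin{subequations}
\begin{align}
\Phi(A)&\le m\log(1+\E|A|^2/m)\le\E|A|^2, \label{eq:p1}\\
\Phi(A,A')&\le\Phi(A)+\Phi(A'), \label{eq:p2}\\
\Phi(A+A')&\le\Phi(\sqrt2A)+\Phi(\sqrt2A'), \label{eq:p3}\\
\Phi(A)&\le I(A;T)+\E|A-g(T)|^2. \label{eq:p4}
\end{align}
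\end{subequations}
The first two are standard. The third follows from \eqref{eq:p2} by splitting the noise into two halves, and the fourth by applying \eqref{eq:p1} conditionally on $T$.

\section{Minimum Interference and Space-Time Designs}
\label{sec:design}
A {\em system} is a rational matrix $\mb{B}=[\mb{B}_1\ \mb{B}_2\ \mb{B}_3\ \mb{B}_4]$ with blocks of size $\ell\times d$. On $n$ channel uses each block acts as $\mb{B}_v\otimes\mb{I}_n$; we omit the tensor factor. We identify $\mathbb{C}^{dn}$ with $\mathbb{R}^{2dn}$, so that every complex matrix is also a real one, and set
$\|\mb{T}\|^2:=\tr(\mb{T}^{\sf T}\mb{T})/(2dn)$ for real matrices $\mb{T}$ of any shape.

We call $\mb{B}$ {\em solvable} if, for some $n$, there are real orthogonal $2dn\times2dn$ matrices $\mb{O}_1,\ldots,\mb{O}_4$ with
\begin{align}
\mb{B}_1\mb{O}_1+\mb{B}_2\mb{O}_2+\mb{B}_3\mb{O}_3+\mb{B}_4\mb{O}_4=\mb{0}.
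\label{eq:design}
\end{align}
We call it {\em approximately solvable} if the norm $\|\cdot\|$ of the left side has infimum zero over all $n$ and all orthogonal $\mb{O}_v$.

Consider a transmitter with four groups of $d$ antennas and input $X=(X_1,\ldots,X_4)$, where $X_v\in\mathbb{C}^{dn}$. Group $v$ is heard with gain $3$ by its own receiver. A further receiver, with $r:=4d+\ell$ antennas, suffers the interference
\[
\mb{S}X:=(X,\mb{B}X).
\]
If \eqref{eq:design} holds, take $X_v=\mb{O}_vQ$ with $Q\sim\mathcal{CN}(0,\mb{I}_{dn})$. Every antenna has unit power, $\mb{B}X=0$, and $X+Z$ consists of four independent looks at $Q$. Hence
\begin{align}
\Phi(3X_v)=dn\log10,\quad v\in[1:4],\qquad \Phi(\mb{S}X)=dn\log5 .
\label{eq:ideal}
\end{align}
No input can approach this performance unless such matrices nearly exist.

\begin{theorem}
\label{thm:rigid}
Fix $\mb{B}$. Suppose that a sequence of inputs, with arbitrary distributions and lengths $n$, satisfies $\E|X_v|^2\le dn$ and
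\begin{align}
\Phi(3X_v)\ge dn\,(\log10-o(1)),\quad v\in[1:4],\qquad
\Phi(\mb{S}X)\le dn\,(\log5+o(1)).
\label{eq:near}
\end{align}
Then $\mb{B}$ is approximately solvable.
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:rigid}.
\end{IEEEproof}

\begin{theorem}
\label{thm:halt}
There is an algorithm that maps each Turing machine to a system $\mb{B}$ such that: if the machine halts, $\mb{B}$ is solvable; if it does not halt, $\mb{B}$ is not approximately solvable.
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:halt}.
\end{IEEEproof}

{\bf Interpretation:}
Mutual information is concave in the vector of SNRs at which the four groups are observed. Thus observing all of them at SNR~$1$ reveals at least as much as observing one of them at SNR~$4$, on average over the groups. For capacity-achieving inputs the latter is $dn\log5$, so \eqref{eq:near} asks for the least possible interference. Near equality in a concavity bound makes a second derivative nearly vanish. That derivative is a quadratic function of the posterior covariance of $X$, from which the $\mb{O}_v$ are read off. We never need to show that the code itself is linear.

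{\bf Example:}
Take $d=1$ and the relations $5\mb{O}_3=3\mb{O}_1+4\mb{O}_2$ and $5\mb{O}_4=3\mb{O}_1+4\jj\mb{O}_2$. There is no solution with $n=1$. With $n=2$, the Alamouti pair $\mb{O}_1(x,y)=(x,y)$, $\mb{O}_2(x,y)=(\bar y,-\bar x)$ gives one. By Theorem~\ref{thm:halt}, the length needed for a general system has no computable bound.

For later use, let $k\ge2$ be an integer, let a second transmitter with $r$ antennas send $U$, and let the interfered receiver observe
\begin{align}
Y_\cc=\mb{S}X+kU+Z_\cc .
\label{eq:yc}
\end{align}
Define the target rates
\begin{align}
R_\pp^\star:=d\log10,\qquad R_\cc^\star:=r\log k^2-d\log5 .
\label{eq:target}
\end{align}
If $\gamma$ is the operator norm of $\mb{S}$, then $\E|\mb{S}X+kU|^2\le rn(k+\gamma)^2$ for any joint law of the inputs. By \eqref{eq:p1},
\begin{align}
h(Y_\cc)-h(Z_\cc)\le n\,(r\log k^2+\Delta_k),\qquad
\Delta_k:=r\log\frac{1+(k+\gamma)^2}{k^2}\ \xrightarrow{k\to\infty}\ 0 .
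\label{eq:hyc}
\end{align}

\section{The Single-Antenna G-CCIC}
\label{sec:relay}
Our first main result already holds for relay networks.

\begin{theorem}
\label{thm:relay}
Let $\mathsf{U}$ be an effective upper bound on $\mathsf{C}^{\rm(det)}$, on $\mathsf{C}^{\rm(rand)}$, or on $\mathsf{C}^{\rm(FD)}$, valid for all relay networks. There is $\varepsilon>0$ such that, for every sufficiently large $K$, some relay network with $K$ transmitting nodes has
\[
\mathsf{U}\ge\mathsf{C}^{\rm(FD)}+\varepsilon K .
\]
Therefore no algorithm approximates any of the three sum-capacities of the G-CCIC to within $\mathsf{GAP}(K)$, for any computable function $\mathsf{GAP}(K)=o(K)$.
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:relay}.
\end{IEEEproof}

{\bf The network:}
Fix a system $\mb{B}$ and integers $k\ge2$ and $\mathsf{G}\ge1$. Compute positive rationals $\beta_\pp,\beta_\cc$ such that
\begin{align}
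R_u:=\log(1+\beta_u^2)\in\left(R_u^\star-2/k,\ R_u^\star-1/k\right),\qquad u\in\{\pp,\cc\}.
\label{eq:beta}
\end{align}
A {\em strong link} has gain $\mathsf{G}$. A {\em module} consists of the following $K_0=8d+2r+12$ relays, with no links other than those listed.
\begin{enumerate}
\item {\em Bottlenecks.} For $u\in\{\pp,\cc\}$, the PTx has a strong link to a node $\mathsf{a}_u$, which is heard by a node $\mathsf{b}_u$ with gain $\beta_u$.
\item {\em Transmit arrays.} Node $\mathsf{b}_\pp$ has strong links to $4d$ nodes, whose inputs form $X$. Node $\mathsf{b}_\cc$ has strong links to $r$ nodes, whose inputs form $U$, and to one more node $\mathsf{g}$.
\item {\em Receive arrays.} Another $4d+r$ nodes observe one coordinate each of $Y_v=3X_v+Z_v$, $v\in[1:4]$, and of $Y_\cc$ in \eqref{eq:yc}. For $v\in\{1,2,3,4,\cc\}$, the nodes observing $Y_v$ have strong links to a node $\mathsf{e}_v$.
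\item {\em Beamforming gates.} A node $\mathsf{o}_\pp$ hears $\mathsf{e}_1,\ldots,\mathsf{e}_4$, each with gain $\beta_\pp/4$. A node $\mathsf{o}_\cc$ hears $\mathsf{e}_\cc$ and $\mathsf{g}$, each with gain $\beta_\cc/2$. Both have strong links to the PRx.
\end{enumerate}
The network $\mathcal{N}(\mb{B},k,\mathsf{G},K)$ has $t=\lfloor(K-1)/K_0\rfloor$ modules in parallel between PTx and PRx; the remaining nodes are isolated. It is acyclic, so it has the form \eqref{eq:model}.

{\bf Interpretation:}
A module can carry $R_\pp+R_\cc$ only if its two bottlenecks carry independent data and both gates attain their full beamforming gain. The latter requires the nodes feeding a gate to send the same signal. So $\mathsf{e}_1,\ldots,\mathsf{e}_4$ must each learn the first data stream, and $\mathsf{e}_\cc$ must learn the second despite the interference. A single flow thus imposes all the conditions in \eqref{eq:near}.

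{\bf Comparisons:}
We note the following.
(i) For relay networks, \cite{adt,nnc,hdrelay} give effective upper bounds within $O(K)$ of capacity. By Theorem~\ref{thm:relay} this order is optimal. The constant $\varepsilon$ depends on the bound.
(ii) No capacity formula for all relay networks, single-letter or not, can be evaluated to a guaranteed accuracy.
(iii) Listing all upper bounds provable in a sound, effectively axiomatized theory is itself an effective upper bound. For each such theory, some networks therefore have true converses that it cannot prove, even with a slack linear in $K$.
(iv) The same networks serve for HD and FD, so the obstruction is not caused by scheduling.

\section{The Five-User MIMO IC}
\label{sec:ic}
With multiple antennas, neither cooperation nor a large number of users is needed.

\begin{theorem}
\label{thm:ic}
Let $\mathsf{U}$ be an effective upper bound on the weighted sum-capacities of the five-user Gaussian MIMO IC. There are $\varepsilon>0$, a weight vector $\mu$, and channels with arbitrarily large $N$ for which
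\[
\mathsf{U}\ge\mathsf{C}_\mu+\varepsilon N .
\]
Therefore no algorithm approximates the capacity region to within $\mathsf{GAP}(N)$ per user, for any computable function $\mathsf{GAP}(N)=o(N)$.
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:ic}.
\end{IEEEproof}

{\bf The channel:}
The users are labeled $\pp,2,3,4,\cc$ and send $X,U_2,U_3,U_4,U$. The channel $\mathcal{I}(\mb{B},k)$ is
\begin{align}
Y_\pp=3X_1+Z_\pp,\qquad
Y_v=\mb{H}_vX+U_v+Z_v,\quad v\in[2:4],\qquad
Y_\cc=\mb{S}X+kU+Z_\cc .
\label{eq:ic}
\end{align}
Here $\mb{H}_v$ is the $4d\times4d$ diagonal matrix that multiplies $X_v$ by $3+3\jj$ and the other three groups by $1/k$. The target rate vector is
\[
\mb{R}^\star:=(R_\pp^\star,\ 4d\log2,\ 4d\log2,\ 4d\log2,\ R_\cc^\star).
\]

{\bf Interpretation:}
Only user $\pp$ causes interference. Users $2,3,4$ ask for their interference-free rates, which forces their receivers to resolve $X$. They play the role of the gate $\mathsf{o}_\pp$. User $\cc$ asks for a rate that requires minimum interference.

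\section{Conclusions}
\label{sec:concl}
We showed that the capacity of Gaussian relay networks, the sum-capacity of the $K$-user G-CCIC, and the capacity region of the five-user Gaussian MIMO IC are uncomputable. For relay networks, the known characterizations to within a linear gap are the best possible up to a constant factor. It remains open whether fewer than five users suffice, whether one fixed Gaussian channel has an uncomputable capacity, and whether $\varepsilon$ in Theorem~\ref{thm:relay} can be chosen independently of the bound.

\appendices

\section{Proof of Theorem~\ref{thm:rigid}}
\label{app:rigid}

\subsection{Derivatives of mutual information}
We may assume that $X$ takes finitely many values. Indeed, conditional expectations of $X$ on finer and finer finite partitions obey the power constraints and converge to $X$ in mean square. For fixed $n$, $\Phi$ is continuous under such convergence. It is lower semicontinuous because it is a mutual information. It is upper semicontinuous because $h(A+Z)$ is a second-moment term minus a divergence from a Gaussian law.

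Let $\nu=2dn$. Let $\xi_v=\sqrt2X_v$ for $v\in[1:4]$ and $\xi_0=\sqrt2\,\mb{B}X$, viewed as real vectors. For $w=(w_0,\ldots,w_4)\in[0,\infty)^5$ and independent standard real Gaussian vectors $N_v$, define
\[
Y(w):=(\sqrt{w_v}\,\xi_v+N_v)_{v\in[0:4]},\qquad
F(w):=\frac{I(X;Y(w))}{dn},\qquad
\mb{\Gamma}_{uv}:={\rm Cov}(\xi_u,\xi_v\,|\,Y(w)).
\]
The function $F$ is continuous, and smooth in the open orthant. For a real channel with one SNR per coordinate and posterior covariance $\mb{\Gamma}$, the gradient of mutual information has entries $\frac12\E[\Gamma_{ii}]$ \cite{gsv}, and its Hessian has entries $-\frac12\E[\Gamma_{ij}^2]$ \cite{pp}. Summing within groups gives
\begin{align}
\partial_vF=\E[\tr\mb{\Gamma}_{vv}]/\nu,\qquad
\partial_u\partial_vF=-\E\|\mb{\Gamma}_{uv}\|^2 .
\label{eq:der}
\end{align}
Thus $F$ is nondecreasing in each variable. It is concave because the entrywise square of a covariance matrix is positive semidefinite.

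\subsection{An interior minimum}
Let $\mb{e}_v$ be the unit vectors and $\mb{1}=(1,\ldots,1)$. By \eqref{eq:near} there are positive $\epsilon\to0$ with
$F(9\mb{e}_v)\ge\log10-\epsilon$ for $v\in[1:4]$ and $F(\mb{1})\le\log5+\epsilon$.
Linear estimation gives $\partial_vF(s\mb{e}_v)\le1/(1+s)$. Integrating from $s$ to $9$,
\[
F(s\mb{e}_v)\ge\log(1+s)-\epsilon,\qquad 0\le s\le9 .
\]
Put $\sigma=w_1+\cdots+w_4$. On the ball $|w-\mb{1}|\le1/2$ we have $3\le\sigma\le5$. Monotonicity in $w_0$ and concavity then give
\[
F(w)\ge\sum_{v=1}^4\frac{w_v}{\sigma}F(\sigma\mb{e}_v)\ge\log(1+\sigma)-\epsilon .
\]
So $\Psi(w):=F(w)-\log(1+\sigma)$ is at least $-\epsilon$ on the ball and at most $\epsilon$ at its center.

Let $w$ minimize $\Psi(w)+\sqrt\epsilon\,|w-\mb{1}|^2$ on the ball. Then $|w-\mb{1}|^2\le2\sqrt\epsilon$, so $w$ is eventually an interior point. There,
\begin{align}
|\nabla\Psi(w)|\le\sqrt\epsilon,\qquad \nabla^2\Psi(w)\succeq-2\sqrt\epsilon\,\mb{I}.
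\label{eq:min}
\end{align}
Let $c=1/(1+\sigma)\in[1/6,1/4]$. By \eqref{eq:der}, the gradient condition yields
\[
\E[\tr\mb{\Gamma}_{00}]/\nu=o(1),\qquad \E[\tr\mb{\Gamma}_{vv}]/\nu=c+o(1),\quad v\in[1:4].
\]
For $v\in[1:4]$, the Hessian condition in the direction $\mb{e}_v$ gives $\E\|\mb{\Gamma}_{vv}\|^2\le c^2+o(1)$. Expanding the square,
\begin{align}
\E\|\mb{\Gamma}_{vv}-c\mb{I}\|^2=o(1).
\label{eq:white}
\end{align}
In the direction $\mb{e}_v-\mb{e}_1$, along which $\sigma$ is constant, it gives
\begin{align}
\E\left[\|\mb{\Gamma}_{vv}\|^2+\|\mb{\Gamma}_{11}\|^2-2\|\mb{\Gamma}_{v1}\|^2\right]\le4\sqrt\epsilon .
\label{eq:align}
\end{align}

\subsection{The orthogonal matrices}
Let $\mb{L}_1,\ldots,\mb{L}_4$, each of size $\nu\times4\nu$, be the block rows of the square root of the posterior covariance of $(\xi_1,\ldots,\xi_4)$. Then $\mb{\Gamma}_{uv}=\mb{L}_u\mb{L}_v^{\sf T}$ and $\tr\mb{\Gamma}_{00}/\nu=\|\sum_v\mb{B}_v\mb{L}_v\|^2$. The bracket in \eqref{eq:align} equals $\|\mb{L}_v^{\sf T}\mb{L}_v-\mb{L}_1^{\sf T}\mb{L}_1\|^2$. We have finitely many nonnegative quantities whose expectations vanish. Hence we can fix one realization of $Y(w)$ for which, for all $v\in[1:4]$,
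\begin{align}
\|\mb{\Gamma}_{vv}-c\mb{I}\|=o(1),\qquad
\|\mb{L}_v^{\sf T}\mb{L}_v-\mb{L}_1^{\sf T}\mb{L}_1\|=o(1),\qquad
\Big\|\sum_{u=1}^4\mb{B}_u\mb{L}_u\Big\|=o(1).
\label{eq:three}
\end{align}
Take polar decompositions $\mb{L}_v=\mb{\Gamma}_{vv}^{1/2}\mb{V}_v$ with $\mb{V}_v\mb{V}_v^{\sf T}=\mb{I}$. Then
\[
\|\mb{L}_v-\sqrt c\,\mb{V}_v\|\le\frac{\|\mb{\Gamma}_{vv}-c\mb{I}\|}{\sqrt c},\qquad
\|\mb{L}_v^{\sf T}\mb{L}_v-c\,\mb{V}_v^{\sf T}\mb{V}_v\|=\|\mb{\Gamma}_{vv}-c\mb{I}\| .
\]
So the last two statements in \eqref{eq:three} also hold with $\mb{V}$ in place of $\mb{L}$. The square matrices $\mb{T}_v:=\mb{V}_v\mb{V}_1^{\sf T}$ therefore satisfy $\|\sum_v\mb{B}_v\mb{T}_v\|=o(1)$ and
\[
\|\mb{T}_v\mb{T}_v^{\sf T}-\mb{I}\|
=\|\mb{V}_v(\mb{V}_1^{\sf T}\mb{V}_1-\mb{V}_v^{\sf T}\mb{V}_v)\mb{V}_v^{\sf T}\|=o(1).
\]
Let $\mb{O}_v$ be an orthogonal polar factor of $\mb{T}_v$. Since $|s-1|\le|s^2-1|$ for every singular value $s$, we get $\|\mb{O}_v-\mb{T}_v\|=o(1)$. Thus $\|\sum_v\mb{B}_v\mb{O}_v\|=o(1)$, as claimed.

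\section{Proof of Theorem~\ref{thm:halt}}
\label{app:halt}

\subsection{The cited result}
A {\em measurement} on $\mathbb{C}^m$ is a finite family of orthogonal projections that sum to the identity. We use ${\rm MIP}^*={\rm RE}$ \cite{mip} in its synchronous form; see also the main theorem of \cite{bcv}.

{\em There is an algorithm that maps a Turing machine to finite sets $\mathcal{Q}$, $\mathcal{A}$ and $\mathcal{F}\subseteq(\mathcal{Q}\times\mathcal{A})^2$ with the following properties. If the machine halts, then for some $m$ there are measurements $(\mb{P}^x_a)_{a\in\mathcal{A}}$ on $\mathbb{C}^m$, one for each $x\in\mathcal{Q}$, with $\mb{P}^x_a\mb{P}^y_b=\mb{0}$ for all $(x,a,y,b)\in\mathcal{F}$. If it does not halt, then for every $m$ and all measurements on $\mathbb{C}^m$,}
\begin{align}
\sum_{(x,a,y,b)\in\mathcal{F}}\frac1m\tr(\mb{P}^x_a\mb{P}^y_b)\ge\frac12 .
\label{eq:mip}
\end{align}
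In the language of games, $\mathcal{F}$ lists the losing answers to the question pairs of positive probability, so the sum in \eqref{eq:mip} is at least the probability of losing. We take $\mathcal{A}$ to be a set of integers. We also add to $\mathcal{F}$ all $(x,a,x,b)$ with $a\ne b$, which preserves both properties.

\subsection{The system}
Let $\mb{J}$ denote multiplication by $\jj$. Introduce unknown real $2n\times2n$ matrices $\mb{K}_+,\mb{K}_-,\mb{K}_0,\mb{K}_0'$, three unknowns $\mb{K}_{xa},\mb{K}_{xa}',\mb{K}_{xa}''$ for each $(x,a)$, and one unknown $\mb{K}_f$ for each $f\in\mathcal{F}$. Let $d$ be their number. Consider the equations
\begin{subequations}
\label{eq:lin}
\begin{align}
&\mb{K}_0'=\mb{J}\mb{K}_0,\qquad
5\mb{K}_{xa}'=3\mb{K}_{xa}+4\mb{K}_0,\qquad
5\mb{K}_{xa}''=3\mb{K}_{xa}+4\mb{K}_0', \label{eq:lin1}\\
&\textstyle\sum_a(\mb{K}_+-\mb{K}_{xa})=2\mb{K}_+,\qquad x\in\mathcal{Q}, \label{eq:lin2}\\
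&\mb{K}_f=\mb{K}_{xa}+\mb{K}_{yb}-\mb{K}_+,\qquad f=(x,a,y,b)\in\mathcal{F}. \label{eq:lin3}
\end{align}
\end{subequations}
We will impose $\mb{K}_\pm=\pm\mb{J}$ separately. We may therefore add a multiple of $\mb{K}_++\mb{K}_-$ to each equation so that its coefficients sum to zero. Numbering the unknowns by $i\in[1:d]$, the equations read $\sum_iE_{qi}\mb{K}_i=\mb{0}$ for a complex rational matrix $\mb{E}$ with $\mb{E}\mb{1}=0$.

Let $\mb{\Pi}_1$ and $\mb{\Pi}_2$ be the orthogonal projections of $\mathbb{C}^d$ onto the span of $\mb{1}$ and onto $(\ker\mb{E})^\perp$. They are rational, and $\mb{\Pi}_2\mb{\Pi}_1=\mb{0}$. For $\mb{K}={\rm diag}(\mb{K}_1,\ldots,\mb{K}_d)$ we have $\mb{K}(\mb{1}\otimes u)=(\mb{K}_iu)_i$. So the equations are equivalent to
\begin{align}
\mb{\Pi}_2\mb{K}\mb{\Pi}_1=\mb{0}.
\label{eq:proj}
\end{align}
Let $\mb{D}_1,\mb{D}_2$ be diagonal with entries $2s/(s^2+1)$ and $(s^2-1)/(s^2+1)$, $s\in[2:d+1]$. Then $\mb{D}_1^2+\mb{D}_2^2=\mb{I}$, and $\mb{\Lambda}:=\mb{D}_1^{-1}\mb{D}_2$ has distinct positive entries. The system $\mb{B}$ consists of the relations
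\begin{align}
\mb{O}_3=\mb{D}_1\mb{O}_1+\mb{D}_2\mb{O}_2,\qquad
\mb{\Pi}_1\mb{O}_4=\mb{\Pi}_1\mb{O}_1,\qquad
\mb{\Pi}_2\mb{O}_4=\mb{\Pi}_2\mb{O}_2,\qquad
\mb{e}_\pm^{\sf T}\mb{O}_2=\pm\jj\,\mb{e}_\pm^{\sf T}\mb{O}_1,
\label{eq:B}
\end{align}
where $\mb{e}_\pm^{\sf T}$ selects the block row indexed by $\pm$.

\subsection{If the machine halts, $\mb{B}$ is solvable}
Take $n=2m$. On $\mathbb{C}^m\oplus\mathbb{C}^m$ let $\tilde{\mb{P}}^x_a=\mb{P}^x_a\oplus\overline{\mb{P}^x_a}$ and
\[
\mb{K}_\pm=\pm\mb{J},\qquad
\mb{K}_0(u,u')=(\overline{u'},-\overline{u}),\qquad
\mb{K}_{xa}=\mb{J}(\mb{I}-2\tilde{\mb{P}}^x_a).
\]
Then \eqref{eq:lin2} holds. Define the other unknowns by \eqref{eq:lin1} and \eqref{eq:lin3}.

The isometry $\mb{K}_0$ squares to $-\mb{I}$, anticommutes with $\mb{J}$, and commutes with each $\tilde{\mb{P}}^x_a$. The same is true of $\mb{K}_0'$. Hence $\mb{K}_{xa}$ anticommutes with both. Moreover, $\tilde{\mb{P}}^x_a+\tilde{\mb{P}}^y_b$ is a projection for $(x,a,y,b)\in\mathcal{F}$. It follows that every $\mb{K}_i$ is antisymmetric and squares to $-\mb{I}$.

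Set $\mb{O}_1=\mb{I}$, $\mb{O}_2=\mb{K}$ and $\mb{O}_3=\mb{D}_1+\mb{D}_2\mb{K}$; all three are orthogonal. By \eqref{eq:proj}, the matrix $\mb{T}=\mb{\Pi}_1+\mb{\Pi}_2\mb{K}$ satisfies $\mb{T}\mb{T}^{\sf T}=\mb{\Pi}_1+\mb{\Pi}_2$. It is thus a partial isometry, and extends to an orthogonal $\mb{O}_4$ with $(\mb{\Pi}_1+\mb{\Pi}_2)\mb{O}_4=\mb{T}$. All of \eqref{eq:B} holds.

\subsection{If $\mb{B}$ is approximately solvable, the machine halts}
Take a sequence of approximate solutions, and write $\approx$ for equality up to $o(1)$ in $\|\cdot\|$. All matrices below have bounded operator norm and $d$ is fixed, so $\approx$ is preserved by sums and products. Multiplying on the right by $\mb{O}_1^{\sf T}$, assume $\mb{O}_1=\mb{I}$. Put $\mb{K}=\mb{O}_2$.

From $\mb{O}_3\mb{O}_3^{\sf T}=\mb{I}$ we get $\mb{D}_2\mb{K}\mb{D}_1+\mb{D}_1\mb{K}^{\sf T}\mb{D}_2\approx\mb{0}$, that is, $\mb{\Lambda}\mb{K}\approx-\mb{K}^{\sf T}\mb{\Lambda}$. Multiplying each side by its transpose gives $\mb{\Lambda}^2\approx\mb{K}^{\sf T}\mb{\Lambda}^2\mb{K}$, so $\mb{K}\mb{\Lambda}^2\approx\mb{\Lambda}^2\mb{K}$. As $\mb{\Lambda}^2$ has distinct entries, the off-diagonal blocks of $\mb{K}$ are $\approx\mb{0}$. The diagonal blocks then satisfy
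\[
\mb{K}_i^{\sf T}\approx-\mb{K}_i,\qquad\mb{K}_i^2\approx-\mb{I}.
\]
The other relations in \eqref{eq:B} give $\mb{K}_\pm\approx\pm\mb{J}$ and
$\mb{\Pi}_2\mb{K}\mb{\Pi}_1\approx\mb{\Pi}_2\mb{O}_4\mb{O}_4^{\sf T}\mb{\Pi}_1=\mb{0}$.
So \eqref{eq:lin} holds approximately.

Squaring the last two equations in \eqref{eq:lin1} shows that $\mb{K}_{xa}$ approximately anticommutes with $\mb{K}_0$ and $\mb{K}_0'$. It therefore approximately commutes with $\mb{K}_0'\mb{K}_0\approx-\mb{J}$. Consequently
$\mb{A}^x_a:=(\mb{I}+\mb{J}\mb{K}_{xa})/2$
is approximately symmetric and idempotent. By \eqref{eq:lin2}, $\sum_a\mb{A}^x_a\approx\mb{I}$. Squaring \eqref{eq:lin3} gives $\mb{A}^x_a\mb{A}^y_b+\mb{A}^y_b\mb{A}^x_a\approx\mb{0}$. Multiplying this by $\mb{A}^x_a$ once on the left and once on the right shows that the two products are approximately equal. Hence
\begin{align}
\mb{A}^x_a\mb{A}^y_b\approx\mb{0},\qquad(x,a,y,b)\in\mathcal{F}.
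\label{eq:orth}
\end{align}

It remains to round to exact measurements. Fix $x$, and let $\mb{W}$ be the symmetric part of $\sum_aa\mb{A}^x_a$. By \eqref{eq:orth} with $y=x$, we have $q(\mb{W})\approx\sum_aq(a)\mb{A}^x_a$ for each fixed polynomial $q$. In particular $q_0(\mb{W})\approx\mb{0}$ for $q_0(z)=\prod_a(z-a)$. Round each eigenvalue of $\mb{W}$ to a nearest element of $\mathcal{A}$, obtaining $\mb{W}'$. Since ${\rm dist}(z,\mathcal{A})\le2^{|\mathcal{A}|}|q_0(z)|$ for real $z$, we have $\mb{W}'\approx\mb{W}$.

Let $q_a$ be the Lagrange interpolation polynomials on $\mathcal{A}$. The matrices $\mb{P}^x_a:=q_a(\mb{W}')$ form a measurement, and $\mb{P}^x_a\approx\mb{A}^x_a$. By \eqref{eq:orth}, these measurements eventually violate \eqref{eq:mip}. So the machine halts.

\section{Proof of Theorem~\ref{thm:relay}}
\label{app:relay}

\subsection{Inner bound}
\begin{lemma}
\label{lem:inner}
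There is a number $L$, computable from $(\mb{B},k)$, such that if $\mb{B}$ is solvable then $\mathcal{N}(\mb{B},k,\mathsf{G},K)$ has
\[
\mathsf{C}^{\rm(det)}\ge\rho(\mb{B},k,\mathsf{G},K):=\frac{t\,(R_\pp+R_\cc)}{1+KL/\log(1+\mathsf{G}^2)} .
\]
\end{lemma}
\begin{IEEEproof}
Each module carries two independent parts $W_\pp,W_\cc$ of the message, at rates just below $R_\pp,R_\cc$. Node $\mathsf{b}_u$ decodes $W_u$ and passes it to all its successors. Treat $n$ channel uses as one symbol, where $n$ is the length of a solution of \eqref{eq:design}. The transmit arrays use independent Gaussian codebooks, with $X_v=\mb{O}_vQ$ as in \eqref{eq:ideal} and $U\sim\mathcal{CN}(0,\mb{I})$.

Each node of a receive array compresses its observation with the test channel $\hat Y=Y+\hat Z$, where $\hat Z$ is Gaussian with variance $\theta=1/(2rk)$. This takes at most $\log(1+P/\theta)$ nats per channel use, where $P$ bounds the received powers of these nodes and is computable from the gains. Given the compression indices, $\mathsf{e}_v$ can decode at any rate below the mutual information between its desired input and $\hat Y_v$. This is standard compress-and-forward over noiseless links \cite{sssk,egk}. Treating $X$ as noise at $\mathsf{e}_\cc$, these rates are
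\begin{align*}
\tfrac1nI(Q;\hat Y_v)&=d\log\left(1+\tfrac{9}{1+\theta}\right)\ge R_\pp^\star-d\theta>R_\pp,\\
\tfrac1nI(U;\hat Y_\cc)&\ge r\log\tfrac{k^2}{1+\theta}-d\log\left(1+\tfrac{4}{1+\theta}\right)\ge R_\cc^\star-r\theta>R_\cc .
\end{align*}
All nodes feeding the gate $\mathsf{o}_u$ now know $W_u$ and send the same codeword. Their gains add up to $\beta_u$, so $\mathsf{o}_u$ decodes $W_u$ and forwards it to the PRx.

These steps are pipelined over frames with two phases. In Phase~1 all links other than the strong ones are used at once. No node both transmits and receives on those links, and the transmitters of strong links are silent. In Phase~2 the strong links, at most $K$ in number, are used one at a time at rate close to $\log(1+\mathsf{G}^2)$. Each must carry fewer than
$L:=1+\max\{R_\pp,R_\cc,\log(1+P/\theta)\}$
nats per channel use of Phase~1. This is a deterministic HD schedule that achieves $\rho$. Note that $L$ does not depend on $n$.
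\end{IEEEproof}

\subsection{Outer bound}
Consider one module in FD over $n$ channel uses. Let $V$ be the pair of sequences sent by $\mathsf{a}_\pp,\mathsf{a}_\cc$, and $Y_{\mathsf{o}}$ the pair received by $\mathsf{o}_\pp,\mathsf{o}_\cc$. Let
\[
\kappa_k:=\sup\ \tfrac1nI(V;Y_{\mathsf{o}}),
\]
over all $n$, all $\mathsf{G}$, all laws of $V$ and all relay strategies that obey the power constraints. The modules act independently on their respective inputs $V$, and the PRx hears the message only through their outputs. By Fano's inequality,
\begin{align}
\mathsf{C}^{\rm(FD)}\le t\,\kappa_k\qquad\text{for every }\mathsf{G}.
\label{eq:kappa}
\end{align}

\begin{lemma}
\label{lem:outer}
If $\mb{B}$ is not approximately solvable, then $\kappa_k<R_\pp+R_\cc$ for all sufficiently large $k$.
\end{lemma}
\begin{IEEEproof}
Fix $k$ with $\kappa_k\ge R_\pp+R_\cc$. Take a sequence of strategies with $I(V;Y_{\mathsf{o}})\ge n(R_\pp+R_\cc)-o(n)$, where $o(n)$ means $n$ times a vanishing quantity. All variables below are blocks of length $n$. The Markov chains we use hold because the module is acyclic and its nodes have independent noises.

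{\em Bottlenecks.} Let $A_u$ be the sequence sent by $\mathsf{b}_u$. Then $I(V;A_u)\le nR_u$ and $I(V;A_\pp,A_\cc)\ge I(V;Y_{\mathsf{o}})$. Since $A_\pp$ and $A_\cc$ are independent given $V$,
\begin{align}
I(A_\pp;A_\cc)=I(V;A_\pp)+I(V;A_\cc)-I(V;A_\pp,A_\cc)=o(n).
\label{eq:indep}
\end{align}

{\em Gates.} Let $\bar T_u$ be the average of the sequences sent to $\mathsf{o}_u$, which thus receives $\beta_u\bar T_u+Z$. By \eqref{eq:p2},
$I(V;Y_{\mathsf{o}})\le\Phi(\beta_\pp\bar T_\pp)+\Phi(\beta_\cc\bar T_\cc)$.
By \eqref{eq:p1}, each term is at most $nR_u$. Hence $\Phi(\beta_u\bar T_u)\ge nR_u-o(n)$, and then $\E|\bar T_u|^2\ge n-o(n)$, again by \eqref{eq:p1}.

Each input $T$ of the gate has $\E|T|^2\le n$. The average of $|T-\bar T_u|^2$ over the inputs equals the average of $|T|^2$ minus $|\bar T_u|^2$. Therefore $\E|T-\bar T_u|^2=o(n)$ for each input. For two inputs $T,T'$ of the same gate, \eqref{eq:p3}, \eqref{eq:p1} and \eqref{eq:p4} give
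\[
\Phi(\beta_u\bar T_u)\le I(T;T')+2\beta_u^2\,\E|T-T'|^2+2\beta_u^2\,\E|\bar T_u-T|^2 .
\]
Thus
\begin{align}
I(T;T')\ge nR_u-o(n).
\label{eq:common}
\end{align}

{\em Multicast.} For distinct $v,v'\in[1:4]$, the inputs of $\mathsf{e}_v$ and $\mathsf{e}_{v'}$ satisfy $T-Y_v-X-T'$. By \eqref{eq:common} and \eqref{eq:beta},
\begin{align}
\Phi(3X_v)=I(X;Y_v)\ge n\,(d\log10-2/k)-o(n).
\label{eq:c1}
\end{align}

{\em Interference.} The inputs of $\mathsf{g}$ and $\mathsf{e}_\cc$ satisfy $T-A_\cc-Y_\cc-T'$. By \eqref{eq:common},
\[
nR_\cc-o(n)\le I(A_\cc,U;Y_\cc)=h(Y_\cc)-h(\mb{S}X+Z_\cc)+I(\mb{S}X+Z_\cc;A_\cc,U).
\]
The last term is at most $I(X;A_\cc,U)\le I(A_\pp;A_\cc)$, which is $o(n)$ by \eqref{eq:indep}. Using \eqref{eq:hyc} and \eqref{eq:beta},
\begin{align}
\Phi(\mb{S}X)\le n\,(d\log5+\Delta_k+2/k)+o(n).
\label{eq:c2}
\end{align}

Suppose $\kappa_k\ge R_\pp+R_\cc$ for infinitely many $k$. For each of them choose a strategy whose $o(n)$ terms in \eqref{eq:c1} and \eqref{eq:c2} are below $n/k$. The resulting inputs satisfy \eqref{eq:near} as $k\to\infty$. By Theorem~\ref{thm:rigid}, $\mb{B}$ is approximately solvable.
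\end{IEEEproof}

\subsection{The gap}
Given a Turing machine, compute $\mb{B}$ by Theorem~\ref{thm:halt}. Run the algorithm of the upper bound in parallel on all networks $\mathcal{N}(\mb{B},k,\mathsf{G},K)$. Accept the machine if some printed number is strictly below the corresponding $\rho(\mb{B},k,\mathsf{G},K)$. Since $\rho$ is a computable real number, such an inequality is eventually detected when it holds.

The accepted machines form a recursively enumerable set. By Lemma~\ref{lem:inner}, none of them halts. The set of all non-halting machines is not recursively enumerable, so some non-halting machine is never accepted. Its system $\mb{B}$ is not approximately solvable, and yet $\mathsf{U}\ge\rho$ on all of its networks.

By Lemma~\ref{lem:outer}, fix $k$ with $\delta:=R_\pp+R_\cc-\kappa_k>0$. For each $K$, choose $\mathsf{G}$ so large that $\rho\ge t(R_\pp+R_\cc-\delta/2)$. By \eqref{eq:kappa},
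\[
\mathsf{U}-\mathsf{C}^{\rm(FD)}\ge\frac{\delta}{2}\left\lfloor\frac{K-1}{K_0}\right\rfloor ,
\]
which proves the first claim with $\varepsilon=\delta/(4K_0)$.

Finally, adding $\mathsf{GAP}(K)$ to the output of an approximation algorithm gives an effective upper bound within $2\,\mathsf{GAP}(K)$ of capacity. If $\mathsf{GAP}(K)=o(K)$, this contradicts the first claim.

\section{Proof of Theorem~\ref{thm:ic}}
\label{app:ic}

\subsection{Inner bound}
If $\mb{B}$ is solvable, then $\mb{R}^\star$ lies in the capacity region of $\mathcal{I}(\mb{B},k)$ for every $k\ge2$. Use independent Gaussian codebooks, with $X$ as in \eqref{eq:ideal} and all other inputs white. Receiver $\pp$ supports the rate $d\log10$. Receiver $v\in[2:4]$ first treats $U_v$ as noise and sees $X_v$ at SNR $18/2=9$. It decodes and removes $X$, and then supports $4d\log2$. Receiver $\cc$ treats $X$ as noise and supports
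\[
\tfrac1n\left[h(Y_\cc)-h(\mb{S}X+Z_\cc)\right]\ge\tfrac1n\left[h(kU)-h(Z_\cc)-\Phi(\mb{S}X)\right]=R_\cc^\star .
\]

\subsection{Outer bound}
We show that if $\mb{B}$ is not approximately solvable, then $\mb{R}^\star$ is outside the capacity region for all large $k$. We use two known facts about the quadratic Wasserstein distance $W_2$ on $\mathbb{C}^m$.
\begin{enumerate}
\item[(a)] If $P_0=\mathcal{CN}(0,2\mb{I})$, then $W_2(P,P_0)^2\le2D(P\|P_0)$ for every law $P$ \cite{talagrand}.
\item[(b)] If $\E|A|^2,\E|A'|^2\le bm$ and $Z$ is independent of $A$ and $A'$, then $|h(A+Z)-h(A'+Z)|\le c_b\sqrt m\,W_2(P_{A+Z},P_{A'+Z})$, where $c_b$ depends only on $b$ \cite{pw}.
\end{enumerate}

Fix $k$ and suppose that $\mb{R}^\star$ is in the capacity region. Take codes with $n\to\infty$, vanishing error probability, and rates tending to $\mb{R}^\star$. Fano's inequality at receivers $\pp$ and $\cc$, the independence of $X$ and $U$, and \eqref{eq:hyc} give
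\begin{align}
\Phi(3X_1)\ge dn\log10-o(n),\qquad
\Phi(\mb{S}X)\le n\,(d\log5+\Delta_k)+o(n).
\label{eq:d1}
\end{align}
Fix $v\in[2:4]$, and put $T=\mb{H}_vX$ and $m=4dn$. Fano's inequality at receiver $v$ gives
\begin{align}
m\log2-o(n)\le I(U_v;Y_v)=h(T+U_v+Z)-h(T+Z)\le\Phi(U_v).
\label{eq:d2}
\end{align}
Hence $D(P_{U_v+Z}\|P_0)\le m\log2-\Phi(U_v)=o(n)$. Adding the independent vector $T$ does not increase $W_2$. So (a) and (b) yield $h(T+U_v+Z)=h(T+\sqrt2Z)+o(n)$. Substituting in \eqref{eq:d2},
\begin{align}
\Phi(T)-\Phi(T/\sqrt2)=o(n).
\label{eq:d3}
\end{align}

By \cite{gsv}, the left side of \eqref{eq:d3} is the integral, over SNRs from $1/2$ to $1$, of the minimum mean-square error in estimating $T$. This error is nonincreasing in the SNR. So $T$ can be estimated from $T+Z$ with mean-square error $o(n)$. The same holds for $X=\mb{H}_v^{-1}T$, since $k$ is fixed. By \eqref{eq:p4}, then \eqref{eq:d3}, and then \eqref{eq:p2} and \eqref{eq:p1},
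\begin{align}
\Phi(3X_1)\le\Phi(T)+o(n)=\Phi(T/\sqrt2)+o(n)\le\Phi(3X_v)+\frac{3dn}{2k^2}+o(n).
\label{eq:d4}
\end{align}
Suppose $\mb{R}^\star$ is in the capacity region for infinitely many $k$. For each of them choose a code whose $o(n)$ terms in \eqref{eq:d1} and \eqref{eq:d4} are below $n/k$. These codes satisfy \eqref{eq:near}, so $\mb{B}$ is approximately solvable by Theorem~\ref{thm:rigid}.

\subsection{The gap}
Let $\mathcal{I}^t(\mb{B},k)$ be the five-user channel whose matrices are block diagonal, with $t$ copies of those in \eqref{eq:ic}. Its capacity region is $t$ times that of $\mathcal{I}(\mb{B},k)$. Indeed, one can code separately on the copies, and a code of length $n$ for $t$ copies is a code of length $tn$ for one copy.

Accept a Turing machine if, for some $(k,t,\mu)$, the upper bound prints a number strictly below $t\,\mu\cdot\mb{R}^\star$ for $\mathcal{I}^t(\mb{B},k)$. By the inner bound, no halting machine is accepted. As in Appendix~\ref{app:relay}, some non-halting machine is not accepted either.

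For its system $\mb{B}$, fix $k$ such that $\mb{R}^\star$ is outside the capacity region of $\mathcal{I}(\mb{B},k)$. That region is compact, convex, and closed under decreasing the rates. So there are a rational probability vector $\mu$ and $\delta>0$ with $\mathsf{C}_\mu=\mu\cdot\mb{R}^\star-\delta$. On $\mathcal{I}^t(\mb{B},k)$ we then have $\mathsf{U}-\mathsf{C}_\mu\ge t\delta$ for every $t$, while $N$ is proportional to $t$. This proves the first claim.

An approximation of the region to within $\mathsf{GAP}(N)$ per user approximates every $\mathsf{C}_\mu$ to within $\mathsf{GAP}(N)$. The second claim follows as in Appendix~\ref{app:relay}.

\end{document}
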